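# On finite flat perfectoid covers

Claude

*Autonomous unpublished manuscript*

This article proves André's flatness lemma and the $p$-adic Kunz theorem with *finite* flat covers. In characteristic $p$ finiteness comes for free. The perfection of an $F$-finite regular ring $R$ is the union of the finite flat algebras $R^{1/p^n}$, and flatness of the first of them already detects regularity. Likewise, the perfection of a finite flat algebra over a perfect ring is a colimit of finite flat algebras. As far as I know, the mixed characteristic statements were not known in this form.

André's lemma [A] enlarges a perfectoid ring by roots of monic polynomials. The original extension is almost flat modulo $p$. That of Bhatt and Scholze ([BS] 7.14) is $p$-completely flat, that of Gabber and Ramero ([GR] 16.9.17) is flat and integral, and that of Česnavičius and Scholze ([CS] 2.3.4) is a colimit of syntomic algebras, not required to be finite.

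The $p$-adic Kunz theorem of Bhatt, Iyengar, and Ma ([BIM] 4.7) covers a regular ring by a product of perfectoid covers of its complete local rings. Towers of finite flat algebras with perfectoid limit are known for complete regular local rings with perfect residue field (see [CS] 3.1.1, [H]). The absolute integral closure of an excellent regular domain is flat modulo $p$ by Bhatt [Bh], but in general it is not flat. The axiomatic perfectoid towers used in [H] are too rigid for the global problem: for graded rings, Yamaguchi [Y] shows that they force the special fiber to be $F$-liftable.

Our substitute for $T^{1/p}$ is a ring $T(u)$. One adjoins to $T$ the $p$-th roots of generators $u$ of $T/p$ over its $p$-th powers, and then divides by $p^{1/p}$ the elements whose $p$-th power is divisible by $p$. The second operation is one step of Roberts' root closure [Rb]; for the relation of the full closure to perfectoidization, see [I], [IS]. The main point is that this single step takes complete intersections to complete intersections. We obtain the following results, in which all noetherian rings and schemes are $p$-torsion free.

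(i) Every perfectoid ring has an absolutely integrally closed extension that is a colimit of finite syntomic covers and has perfectoid completion (1.4).

(ii) A noetherian ring $R$ with $p$ in its Jacobson radical and $R/p$ $F$-finite is regular if and only if the finite $R$-algebra $R(u)$ is flat (2.4).

(iii) Every regular separated noetherian scheme with $F$-finite reduction has a tower of finite syntomic covers whose limit has perfectoid completion (3.1).

(iv) Every regular ring has a functorial integral faithfully flat extension with perfectoid completion (3.2).

In (iv) no finiteness is assumed, but I obtain the approximation by finite flat algebras only over each local ring.

Section 1 treats André's lemma by an explicit system of equations. Section 2 recognizes in these equations a local presentation of $T(u)$ and deduces (ii). Section 3 iterates the construction.

## 1. André's lemma.

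**1.1.** *Conventions.* We fix a prime $p$. A *finite syntomic cover* of a ring $A$ is a finite locally free $A$-algebra of everywhere positive rank whose fibers are local complete intersections. An *ind-finite syntomic cover* is a filtered colimit of such algebras. Since finite syntomic covers are finitely presented, ind-finite syntomic covers are stable under base change, composition, and filtered colimits. Hence they are stable under arbitrary tensor products.

A *global complete intersection* over $A$ is an algebra $A[x_1,\dots,x_n]/(f_1,\dots,f_c)$ whose nonempty fibers have dimension $n-c$. It is syntomic, in particular flat, over $A$ ([St] 00SW).

A noetherian ring is *lci* if each of its completed local rings is the quotient of a regular local ring by a regular sequence. The kernel of any surjection from a regular local ring onto such a completed local ring is then generated by a regular sequence.

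**1.2.** *Preperfectoid rings.* Perfectoid rings are understood as in [BMS] 3.5. Let $T$ be a $p$-torsion free ring and $\varpi\in T$ an element with $\varpi^pT=pT$. We call $T$ *preperfectoid* (with respect to $\varpi$) if the Frobenius map $T/\varpi\to T/p$ is bijective. By [BMS] 3.9 and 3.10, a $p$-torsion free perfectoid ring is preperfectoid, and the $p$-adic completion of a preperfectoid ring is perfectoid.

Let $T\to T'$ be a map of $p$-torsion free rings, and let $\varpi\in T'$ satisfy $\varpi^pT'=pT'$. We say that the map is a *Frobenius step* with respect to $\varpi$ if

(a) every element of $T$ becomes a $p$-th power in $T'/p$;

(b) every $b\in T$ with $b^p\in pT$ becomes divisible by $\varpi$ in $T'$.

**Lemma.** *If each map $T_n\to T_{n+1}$, $n\ge0$, is a Frobenius step with respect to some $\varpi_{n+1}\in T_{n+1}$, then $\varinjlim T_n$ is preperfectoid with respect to $\varpi_1$.*

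*Proof.* By (b), for $n\ge1$ one has $\varpi_1=\varpi_{n+1}w$ with $w\in T_{n+1}$. Both $\varpi_1^p$ and $\varpi_{n+1}^p$ are unit multiples of the nonzerodivisor $p$, so $w$ is a unit. Thus all the $\varpi_n$ generate the same ideal of the colimit. Now (a) gives surjectivity of Frobenius and (b) gives injectivity. ∎

**1.3.** *The equations.* Let $A$ be preperfectoid with respect to $\varpi$, and let
$$B=A[x_1,\dots,x_n]/(f_1,\dots,f_c)$$
be a global complete intersection. Extend the Frobenius isomorphism $A/\varpi\to A/p$ to a ring isomorphism
$$\sigma:(A/\varpi)[y_1,\dots,y_n]\xrightarrow{\ \sim\ }(A/p)[x_1,\dots,x_n],\qquad y_i\mapsto x_i .$$
Choose $g_j\in A[y]$ with $\sigma(g_j)=f_j$. Then $g_j^p\equiv f_j(y_1^p,\dots,y_n^p)$ modulo $p$, so one can write
$$f_j(y^p)=g_j^p-\varpi^ph_j,\qquad h_j\in A[y].\tag{1.3.1}$$
Set
$$B':=A[y_1,\dots,y_n,z_1,\dots,z_c]\big/\big(g_j-\varpi z_j,\ z_j^p-h_j\big)_{1\le j\le c}.\tag{1.3.2}$$
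By (1.3.1), $f_j(y^p)$ vanishes in $B'$, so $x_i\mapsto y_i^p$ defines a map $B\to B'$.

**Proposition.** *The algebra $B'$ is a global complete intersection over $A$. The map $B\to B'$ is finite and injective, and it is a Frobenius step with respect to $\varpi$.*

*Proof.* The $y_i$ are integral over $B$, and the $z_j$ are integral over $A[y]$. So $B'$ is finite over $B$, and its fibers over $A$ have dimension at most $n-c$. They are cut out by $2c$ equations in $n+c$ variables, so the nonempty ones have dimension exactly $n-c$. Thus $B'$ is a global complete intersection. Both $B$ and $B'$ are flat over $A$, hence $p$-torsion free.

After inverting $p$ we can eliminate the $z_j$, and (1.3.1) gives
$$B'[1/p]=B[1/p][y]/(y_i^p-x_i).$$
This algebra is free of positive rank over $B[1/p]$, so $B\to B'$ is injective.

Condition (a) holds because the $x_i$ and the elements of $A$ are $p$-th powers in $B'/p$. For (b), represent $b$ by a polynomial $q\in A[x]$, so that $q^p\in(p,f_1,\dots,f_c)$. One has $\sigma(q(y^p))=q(x)^p$. Applying $\sigma^{-1}$, we get $q(y^p)\in(\varpi,g_1,\dots,g_c)$ in $A[y]$. The image of this ideal in $B'$ lies in $\varpi B'$, and $q(y^p)$ represents the image of $b$. ∎

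Iterating the proposition and applying the lemma in 1.2, we get:

**Corollary.** *There is a sequence $B=B_0\subset B_1\subset\cdots$ of finite $B$-algebras, all global complete intersections over $A$, whose union $B_\infty$ is preperfectoid with respect to $\varpi$. If $B$ is a finite syntomic cover of $A$, then so is every $B_m$.* ∎

*Remark.* Dividing an equation by a distinguished element and then imposing a monic relation of degree $p$ is also how prismatic envelopes of regular sequences are built; see [BS] 3.13. Related blow-up algebras occur in [GR] 16.9 and [CS] 2.3. What matters in (1.3.2) is that each stage is finite over the previous one, and that no completion is taken.

**1.4.** *The flatness lemma.* Recall that a ring is absolutely integrally closed if every monic polynomial of positive degree over it has a root.

**Theorem.** *Every perfectoid ring $R$ has an ind-finite syntomic cover $R'$ that is absolutely integrally closed and has perfectoid $p$-adic completion.*

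*Proof.* (i) Let $A$ be preperfectoid with respect to $\varpi$. Suppose $C_1,C_2$ are flat $A$-algebras that are preperfectoid with respect to $\varpi$. Then $C_1\otimes_AC_2$ is flat over $A$, hence $p$-torsion free. Its Frobenius map
$$C_1/\varpi\otimes_{A/\varpi}C_2/\varpi\longrightarrow C_1/p\otimes_{A/p}C_2/p$$
is the tensor product of two isomorphisms over an isomorphism. So $C_1\otimes_AC_2$ is preperfectoid with respect to $\varpi$. Passing to the colimit, we get the same for infinite tensor products.

(ii) For each monic $P\in A[x]$ of positive degree, apply the corollary in 1.3 to $A[x]/(P)$. Let $A^+_1$ be the tensor product over $A$ of all the resulting algebras. It is an ind-finite syntomic cover of $A$, it is preperfectoid with respect to $\varpi$ by (i), and every $P$ has a root in it. Repeat the construction with $A_1^+$ in place of $A$, and so on. The colimit of this sequence is a preperfectoid, absolutely integrally closed, ind-finite syntomic cover of $A$. This proves the theorem when $R$ is $p$-torsion free.

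(iii) For general $R$ we use two facts from [CS] 2.1.11 and 2.1.12. Every perfectoid ring is a quotient of a $p$-torsion free one, and the $p$-adically completed tensor product of perfectoid algebras over a perfectoid ring is perfectoid.

Write $R$ as a quotient of a $p$-torsion free perfectoid ring $\tilde R$. Take $\tilde R'$ as in (ii), and set $R':=\tilde R'\otimes_{\tilde R}R$. This is an ind-finite syntomic cover of $R$. It is absolutely integrally closed, being a quotient of $\tilde R'$. Its completion is the completed tensor product over $\tilde R$ of $R$ with the completion of $\tilde R'$, hence is perfectoid. ∎

## 2. The ring $T(u)$ and Kunz's theorem.

**2.1.** *The construction.* Let $T$ be a $p$-torsion free ring and $u=(u_a)_{a\in I}$ a family of its elements. Set
$$T[u^{1/p}]:=T[y_a]_{a\in I}/(y_a^p-u_a),\qquad J:=\{b\in T[u^{1/p}] : b^p\in pT[u^{1/p}]\}.$$
Then $J$ is an ideal containing $p$. Adjoin a new element $\varpi$ subject to $\varpi^p=p$. We define
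$$T(u)\subset T[u^{1/p}][1/p][\varpi]/(\varpi^p-p)$$
as the subring generated by $T[u^{1/p}]$, $\varpi$, and $\varpi^{-1}J$. It contains $T$ and is $p$-torsion free. It is integral over $T$, since $(b/\varpi)^p\in T[u^{1/p}]$ for $b\in J$. One has
$$T(u)[1/p]=T[1/p][\varpi,y_a]/(\varpi^p-p,\ y_a^p-u_a).\tag{2.1.1}$$

A morphism of pairs $(T,u)\to(T',u')$ consists of a ring map and a map of index sets compatible with the families. The following properties are immediate from the definition.

(i) $T(u)$ is functorial in $(T,u)$ and commutes with filtered colimits of pairs.

(ii) Its formation commutes with localization of $T$, since the kernel of Frobenius does.

(iii) Replacing $u_a$ by $v_a^pu_a$, with $v_a\in T^\times$, does not change $T(u)$: it amounts to replacing $y_a$ by $v_ay_a$.

**2.2.** *Generating families.* Consider the ring homomorphism
$$\theta:T[u^{1/p}]\to T/p,\qquad \theta(t)=t^p\ \ (t\in T),\qquad\theta(y_a)=u_a .$$
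It is unaffected by the rescaling in 2.1(iii). The ring $T/p$ is a subring of $T[u^{1/p}]/p$, and in the latter ring one has
$$\theta(b)=b^p.\tag{2.2.1}$$
Indeed, both sides are ring homomorphisms and they agree on generators. Hence $J=\operatorname{Ker}\theta$.

We say that $u$ is *generating* if $\theta$ is surjective, i.e., if the $u_a$ generate $T/p$ as an algebra over its subring of $p$-th powers. A finite generating family exists if and only if $T/p$ is $F$-finite.

If $u$ is generating, then $T\to T(u)$ is a Frobenius step with respect to $\varpi$. Condition (a) follows from (2.2.1), and (b) holds by the definition of $J$.

**2.3.** *Complete intersections.*

**Theorem.** *Let $T$ be a noetherian $p$-torsion free lci ring and $u$ a finite generating family.*

*(i) The ring $T(u)$ is finite over $T$ and lci. Each of its primes has the same height as its contraction to $T$.*

*(ii) If $T$ is a finite syntomic cover of a regular ring $R$, then so is $T(u)$.*

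*Proof.* (i) The ideal $J$ is finitely generated, so the integral $T$-algebra $T(u)$ is finite. By 2.1(ii), we may assume that $T$ is local, with maximal ideal $\mathfrak m$ and residue field $k$, and consider only the maximal ideals of $T(u)$. If $p\notin\mathfrak m$, the assertion follows from (2.1.1). So let $p\in\mathfrak m$.

(a) *We may assume that $T$ is complete.* View $\theta$ as a surjection of finite $T$-modules $T[u^{1/p}]\to F_*(T/p)$. The powers of $\mathfrak m$ and of $\mathfrak m^{[p]}$ define the same topology on $T/p$, so
$$F_*(T/p)\otimes_T\hat T=F_*(\hat T/p).$$
Thus $\theta\otimes\hat T$ is the map $\theta$ for $(\hat T,u)$. It follows that $u$ is generating for $\hat T$ and that the formation of $J$ commutes with completion. Since $\hat T$ is flat over $T$, we get $T(u)\otimes_T\hat T=\hat T(u)$. This ring is the product of the completions of $T(u)$ at its maximal ideals.

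(b) *There is a surjection $Q\to T$ from a complete regular local ring $Q$, in which $p\ne0$ and $Q/p$ is regular, such that some lifts $x_a\in Q$ of the $u_a$ form a $p$-basis of $Q/p$.* The last condition means that the monomials in the $x_a$ with all exponents less than $p$ form a basis of $Q/p$ over $(Q/p)^p$.

By Cohen's theorem there is a surjection $Q_0=C[[t_1,\dots,t_e]]\to T$, where $C$ is a Cohen ring of $k$ and $e$ is the embedding dimension of $T/p$. The kernel of $Q_0/p\to T/p$ lies in the square of the maximal ideal. So, with differentials taken over $\mathbb F_p$,
$$\Omega_{Q_0/p}\otimes k\xrightarrow{\ \sim\ }\Omega_{T/p}\otimes k .$$
The $du_a$ span the target. Choose $I_0\subset I$ such that the $du_a$, $a\in I_0$, form a basis, and choose lifts $\tilde u_a\in Q_0$ of all the $u_a$.

Let $Q$ be the power series ring over $Q_0$ in new variables $s_a$, $a\in I\smallsetminus I_0$, which we map to $0\in T$. Set $x_a:=\tilde u_a$ for $a\in I_0$, and $x_a:=\tilde u_a+s_a$ otherwise. Then the $dx_a$, $a\in I$, form a basis of $\Omega_{Q/p}\otimes k$.

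The finite radicial extension $(Q/p)^p[x_a]_{a\in I}\subset Q/p$ is unramified by Nakayama's lemma, hence trivial. So our $p^{|I|}$ monomials span $Q/p$ over $(Q/p)^p$. On the other hand, $Q/p$ is a power series ring over the $F$-finite field $k$. It therefore has a $p$-basis, of cardinality $\dim_k\Omega_{Q/p}\otimes k=|I|$, and is free of rank $p^{|I|}$ over $(Q/p)^p$. Hence the monomials form a basis.

(c) *A presentation.* Set $N:=\dim Q$ and $Q_1:=Q[x^{1/p}]$. By (b), the map $\theta$ for $(Q,x)$ induces an isomorphism $Q_1/p\to Q/p$. So $Q_1$ is a regular local ring of dimension $N$.

Since $T$ is lci, we have $T=Q/(f_1,\dots,f_c)$ with $\dim T=N-c$. Choose $g_j\in Q_1$ with $\theta(g_j)=f_j$ modulo $p$. By (2.2.1),
$$f_j=g_j^p-ph_j,\qquad h_j\in Q_1 .$$
We have $T[u^{1/p}]=Q_1/(f_1,\dots,f_c)$. Its ideal $J=\operatorname{Ker}\theta$ is generated by $p,g_1,\dots,g_c$, because $\theta$ identifies $Q_1/(p,g_1,\dots,g_c)$ with $Q/(p,f_1,\dots,f_c)$. Set
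$$E:=Q_1[\varpi,z_1,\dots,z_c]\big/\big(\varpi^p-p,\ g_j-\varpi z_j,\ z_j^p-h_j\big).\tag{2.3.1}$$
As in 1.3, the $f_j$ vanish in $E$, the ring $E$ is finite over $T$, and $E[1/p]$ is the ring (2.1.1). The image of $E$ in $E[1/p]$ is generated by $T[u^{1/p}]$, $\varpi$, and the $g_j/\varpi$. Since $p/\varpi=\varpi^{p-1}$, this image is $T(u)$.

(d) *Counting dimensions.* A maximal ideal $\mathfrak n$ of $E$ comes from a maximal ideal of $Q_1[\varpi,z]$ lying over the maximal ideal of $Q_1$. The corresponding local ring is regular of dimension $N+c+1$. Its quotient by the $2c+1$ equations of (2.3.1) together with $p$ is $E_{\mathfrak n}/p$. Since $E$ is finite over $T$,
$$\dim E_{\mathfrak n}/p\le\dim T/p=N-c-1=(N+c+1)-(2c+2).$$
So these $2c+2$ elements form a regular sequence. Thus $E_{\mathfrak n}$ is a complete intersection of dimension $N-c=\dim T$, and $p$ is a nonzerodivisor in it. Hence $E$ is $p$-torsion free, and $E=T(u)$ by (c). This proves (i).

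(ii) Let $\mathfrak q$ be a prime of $T(u)$ lying over $\mathfrak r\subset R$. By (i) and flatness of $T$ over $R$, the Cohen–Macaulay ring $T(u)_{\mathfrak q}$ has the same dimension as $R_{\mathfrak r}$. The fiber has dimension $0$, so $T(u)_{\mathfrak q}$ is flat over the regular ring $R_{\mathfrak r}$ ([St] 00R4). The fiber is the quotient of a complete intersection by a regular sequence, so it is a complete intersection. The rank is everywhere positive because $R\to T(u)$ is injective. ∎

*Remark.* For complete intersections, [BM+] proves by prismatic methods that the perfectoidization is Cohen–Macaulay. The theorem is a noetherian counterpart of that result.

**2.4.** *A criterion for regularity.*

**Theorem.** *Let $R$ be a noetherian $p$-torsion free ring with $p$ in its Jacobson radical, and let $u$ be a finite generating family. The following are equivalent.*

*(i) $R$ is regular.*

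*(ii) The finite $R$-algebra $R(u)$ is flat.*

*(iii) There are a finite faithfully flat $R$-algebra $S$ and a nonzerodivisor $\varpi$ in the Jacobson radical of $S$ such that $R\to S/\varpi$ factors as*
$$R\to R/p\xrightarrow{\ F\ }R/p\to S/\varpi,\tag{2.4.1}$$
*where $F$ is the Frobenius endomorphism.*

*Proof.* The theorem in 2.3 shows that (i) implies (ii).

If (ii) holds, take $S=R(u)$. Since $J\subset\varpi S$, the map $R[u^{1/p}]\to S/\varpi$ factors through the surjection $\theta$. This gives (2.4.1).

For the last implication we adapt Rodicio's proof [Rd] of Kunz's theorem. Write $H_2$ for André–Quillen homology. We need two facts (see [MR]).

- A noetherian local ring $(A,k)$ is regular if and only if $H_2(A,k,k)=0$.
- (Avramov [Av].) If $(A,k)\to(B,\ell)$ is a local homomorphism of noetherian local rings of finite flat dimension, then $H_2(A,k,\ell)\to H_2(B,\ell,\ell)$ is injective.

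Assume (iii). Let $\mathfrak m$ be a maximal ideal of $R$, and let $\mathfrak n$ be a maximal ideal of $S$ above it. Denote their residue fields by $k$ and $\ell$. The local map $R_{\mathfrak m}\to S_{\mathfrak n}/\varpi$ has flat dimension at most $1$, so it induces an injection on $H_2$.

By (2.4.1), this local map factors through the Frobenius endomorphism of $R_{\mathfrak m}/p$. Frobenius induces zero on André–Quillen homology: it extends termwise to a simplicial polynomial resolution of $k$, where it kills all differentials. Hence $H_2(R_{\mathfrak m},k,\ell)=0$, and $R_{\mathfrak m}$ is regular. ∎

## 3. Perfectoid covers of regular schemes.

**3.1.** *The $F$-finite case.* A noetherian scheme $X$ has an *ample family* if there are line bundles $L_j$ with sections $s_j$ whose nonvanishing loci $X_{s_j}$ are affine and cover $X$. This holds if $X$ is quasi-projective over a ring. It also holds if $X$ is regular and separated ([SGA6] II 2.2.7.1).

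**Theorem.** *Let $X$ be a noetherian lci scheme with an ample family. Suppose that $\mathcal O_X$ is $p$-torsion free and $X\otimes\mathbb F_p$ is $F$-finite. Then there is a tower of finite surjections*
$$X=X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots$$
*of $p$-torsion free lci schemes such that, for every affine open $U\subset X$, the ring $\varinjlim\Gamma(U\times_XX_n,\mathcal O)$ is preperfectoid. If $X$ is regular, then every $X_n\to X$ is a finite syntomic cover.*

*Proof.* Take finitely many $(L_j,s_j)$ as above, and choose a finite generating family in each $\Gamma(X_{s_j},\mathcal O)$. For $m$ large, each member of the $j$-th family has the form $u_a/s_j^{pm}$ with $u_a\in\Gamma(X,L_j^{pm})$. Setting $M_a:=L_j^m$, we get finitely many sections $u_a\in\Gamma(X,M_a^p)$.

Let $Z$ be the subscheme of the total space of $\bigoplus M_a$ given by the equations $y_a^p=u_a$. Over an affine open $\operatorname{Spec}T$ on which the $M_a$ are trivialized, $Z$ is $\operatorname{Spec}T[u^{1/p}]$. By 2.1(ii) and (iii), the schemes $\operatorname{Spec}T(u)$ glue to a $Z$-scheme $X_1$, with a global function $\varpi_1$ such that $\varpi_1^p=p$.

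The maps $\theta$ glue to a morphism of quasi-coherent $\mathcal O_X$-modules $\mathcal O_Z\to F_*(\mathcal O_X/p)$. It is surjective over each $X_{s_j}$, hence everywhere. So the theorem in 2.3 applies locally, and $X_1$ is finite over $X$ and lci. It maps onto $X$ because $\mathcal O_X\subset\mathcal O_{X_1}$.

Let $U\subset X$ be any affine open. Then $\Gamma(U,\mathcal O)\to\Gamma(U\times_XX_1,\mathcal O)$ is a Frobenius step with respect to $\varpi_1$. Indeed, $\theta$ is surjective on sections over $U$, which gives (a) by (2.2.1), and (b) can be checked locally.

Being finite over $X$, the scheme $X_1$ has an ample family and $F$-finite reduction. So we can repeat the construction. The colimits are preperfectoid by the lemma in 1.2. The last assertion follows by induction from part (ii) of the theorem in 2.3; its proof is local on $X_n$. ∎

*Remark.* Flatness is asserted over $X$, not over the preceding layer. By 2.4, the map $X_{n+1}\to X_n$ fails to be flat over every singular point of $X_n$ of characteristic $p$.

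**3.2.** *Arbitrary regular rings.* Without $F$-finiteness we adjoin roots of all elements. For a $p$-torsion free ring $T$, set $T^\sharp:=T(u)$, where $u$ is indexed by $T\times T\times\mathbb N$ and
$$u_{(t,s,n)}:=ts^{p-1}.$$
The redundant indices will be convenient when we localize. Let $T^\infty$ be the colimit of $T\to T^\sharp\to T^{\sharp\sharp}\to\cdots$. This is an integral extension of $T$, functorial in $T$. It is preperfectoid by 2.2 and the lemma in 1.2.

**Theorem.** *Let $R$ be a noetherian $p$-torsion free ring.*

*(i) If $R$ is regular, then $R^\infty$ is faithfully flat over $R$. For every prime $\mathfrak p\subset R$, the algebra $R^\infty\otimes_RR_{\mathfrak p}$ is an ind-finite syntomic cover of $R_{\mathfrak p}$.*

*(ii) If $p$ lies in the Jacobson radical of $R$ and $R^\infty$ is flat over $R$, then $R$ is regular.*

*Proof.* (i) Call a ring map $A\to S$ *elementary* if $A$ is a $p$-torsion free regular ring essentially of finite type over $\mathbb Z$ and $S$ is a finite syntomic cover of $A$. Then $S$ is noetherian, $p$-torsion free, and lci, and $S/p$ is $F$-finite.

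Call a map $A\to T$ *approximable* if it is the colimit of a directed system of elementary maps $A_i\to S_i$. In that case $T=\varinjlim A\otimes_{A_i}S_i$ is an ind-finite syntomic cover of $A$.

(a) *Let $A\to T$ be approximable, and let $v=(v_a)_{a\in I}$ be a family in which every element of $T$ occurs infinitely often. Then $A\to T(v)$ is approximable.*

Consider triples $(i,I',w)$, where $I'\subset I$ is finite and $w=(w_a)_{a\in I'}$ is a family in $S_i$ that lifts $(v_a)_{a\in I'}$. Write $(i,I',w)\le(j,I'',w')$ if $i\le j$, $I'\subset I''$, and $w'_a$ is the image of $w_a$ for $a\in I'$. The triples form a directed set, and the colimit of the pairs $(S_i,w)$ is $(T,v)$.

The triples for which $w$ is generating are cofinal. Indeed, we can append to $w$ a finite generating family of $S_i$, giving its members distinct unused indices of $I$ at which $v$ takes their images in $T$. For such a triple, $A_i\to S_i(w)$ is elementary by the theorem in 2.3. Now use 2.1(i).

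(b) *If $T$ is a $p$-torsion free $R$-algebra and $R_{\mathfrak p}\to T_{\mathfrak p}$ is approximable, then so is $R_{\mathfrak p}\to(T^\sharp)_{\mathfrak p}$.*

By 2.1(ii), $(T^\sharp)_{\mathfrak p}=T_{\mathfrak p}(u)$. Whenever $s$ is invertible in $T_{\mathfrak p}$, property 2.1(iii) lets us replace $u_{(t,s,n)}$ by $t/s$. In the resulting family every element of $T_{\mathfrak p}$ occurs infinitely often, so (a) applies.

(c) By a theorem of Popescu [P], every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$. For $R_{\mathfrak p}$ these are domains in which $p\ne0$. So the identity map of $R_{\mathfrak p}$ is approximable.

By (b), the localization at $\mathfrak p$ of each of $R^\sharp,R^{\sharp\sharp},\dots$ is an ind-finite syntomic cover of $R_{\mathfrak p}$. The same is then true of their colimit. In particular $R^\infty$ is flat over $R$. It is faithfully flat because it is an integral extension.

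(ii) Since $R$ is noetherian, the $p$-adic completion of the flat algebra $R^\infty$ is flat ([St] 0912). It is faithfully flat, because every maximal ideal of $R$ contains $p$ and $R^\infty/p$ is faithfully flat over $R/p$. It is also perfectoid. By [BIM] 4.7, a noetherian ring that has $p$ in its Jacobson radical and admits a faithfully flat perfectoid algebra is regular. ∎

*Remark.* If $R$ itself is a filtered colimit of $p$-torsion free regular rings essentially of finite type over $\mathbb Z$, then step (a) shows that $R^\infty$ is an ind-finite syntomic cover of $R$, without localizing. By Néron–Popescu desingularization, this applies to every $p$-torsion free regular $\mathbb Z_{(p)}$-algebra with $R/p$ regular. I do not know whether the same conclusion holds for every regular ring.

## Index of notation.

Finite and ind-finite syntomic covers, global complete intersection, lci 1.1; preperfectoid, Frobenius step 1.2; $B'$, $B_\infty$ 1.3; $T[u^{1/p}]$, $J$, $T(u)$ 2.1; $\theta$, generating family 2.2; $T^\sharp$, $T^\infty$ 3.2.
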